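\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bj}{\mathbf j}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\title[Eulerian solutions of compressible semigeostrophic equations]{Linearized Monge-Amp\`ere estimates and global Eulerian solutions of the compressible semigeostrophic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
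We prove that the compressible semigeostrophic equations and the semigeostrophic shallow water equations have global weak solutions in physical variables. The domain is an arbitrary bounded domain, vacuum is allowed, and the initial state is any stable Lipschitz state whose potential vorticity has a positive lower bound. The result also covers incompressible flow in nonconvex domains. The proof rests on local gradient and capacity estimates for the linearized Monge-Amp\`ere operator, which apply when the Hessian determinant is bounded on one side only.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with global weak solutions of semigeostrophic systems of the form
\begin{equation}\label{SG}
\left\{
\begin{aligned}
&(\partial_t+\bu\cdot D)DP=b(x,DP),\\
&\partial_t\sigma+\dv(\sigma\bu)=0,\qquad \sigma=w\,(P-\Phi)_+^m
\end{aligned}\right.
\end{equation}
in a bounded connected open set $\Omega\subset\R^n$ $(n\ge2)$. Nothing is assumed about $\partial\Omega$. The unknowns are the velocity $\bu$ and the potential $P_t=P(t,\cdot)$. By Cullen's stability principle \cite{Cu}, $P_t$ is required to be the restriction of a convex function on $\R^n$. The weight $w$ is positive and continuous on $\R^n$, and
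\[
\Phi(x)=\frac\kappa2|x|^2,\qquad b(x,y)=J\big(y-a(y)x\big),
\]
where $J$ is a constant skew-symmetric matrix and $a$ is an affine function with $JDa=0$. We consider three cases:
\begin{enumerate}
\item[(C)] $m>1$ and $\kappa=0$;
\item[(S)] $m=1$ and $\kappa=1$;
\item[(I)] $m=0$ and $\kappa=0$, which means $\sigma=w$.
\end{enumerate}
Case (C) contains the three-dimensional compressible semigeostrophic equations for the atmosphere, with a general geopotential and arbitrary orography; see Section~\ref{sec:app}. Case (S) contains the shallow water model, and (I) the incompressible model.

The global theory of \eqref{SG} has mostly been developed in dual variables. Let $K$ be the closed convex hull of $\Omega$. For a convex function $P$, put
\begin{gather*}
P^*(y)=\max_{x\in K}\big(x\cdot y-P(x)\big),\\
\sigma[P]=1_\Omega\,w\,(P-\Phi)_+^m,\qquad \rho[P]=(DP)_\#\sigma[P].
\end{gather*}
The bound $\rho[P]\le\Lambda$ says that the potential vorticity $\det D^2P/\sigma$ is at least $1/\Lambda$. By a \emph{dual solution} we mean a family of convex functions $P_t$, $t\ge0$, uniformly Lipschitz on bounded time intervals, such that $\rho_t=\rho[P_t]$ is nonzero, uniformly bounded, weakly continuous in $t$, and satisfies
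\begin{equation}\label{dual}
\partial_t\rho+\dv\big(\rho\,b(DP_t^*(y),y)\big)=0
\end{equation}
in the sense of distributions. Dual solutions were constructed by Benamou and Brenier \cite{BB} for incompressible flow, by Cullen and Gangbo \cite{CuG} for shallow water, and by Cullen and Maroofi \cite{CM} for compressible flow. Cullen and Feldman \cite{CF} obtained from them Lagrangian solutions in physical space; see \cite{CGP} for the compressible case. These constructions do not produce the velocity $\bu$, which has disappeared from \eqref{dual}.

Recovering $\bu$ is a problem about the linearized Monge-Amp\`ere equation. In case (I) with $w=1$, one has formally $\bu\circ DP^*=Dv+D^2P^*\,b$, where $v=\partial_tP^*$ solves
\begin{equation}\label{LMA}
U^{ij}D_{ij}v=-\dv(\rho b)
\end{equation}
and $(U^{ij})$ is the cofactor matrix of $D^2P^*$. Loeper \cite{Lo} proved an energy estimate for \eqref{LMA}, which controls the velocity as a measure. When $\det D^2P^*$ lies between two positive constants, the theory of Caffarelli and Guti\'errez \cite{CG} applies. Under this condition, H\"older estimates for equations of the form \eqref{LMA} were obtained by Le \cite{Le} in the plane, by Cui, Wang and Zhou \cite{CWZ} when the right-hand side has a sign, and by Cui, Gu, Le, Wang and Zhou \cite{CGLWZ} in general. Planar gradient estimates for the homogeneous equation are due to Wang and Zhou \cite{WZ}.

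Two-sided bounds also underlie the Eulerian existence theorems of Ambrosio, Colombo, De Philippis and Figalli, which are the closest predecessors of this work. Using the $W^{2,1}$ estimate of \cite{DF}, they treated incompressible flow on the two-dimensional torus \cite{ACDF}, and in three-dimensional convex domains when $\rho_0$ is locally bounded below on all of $\R^3$ and decays at infinity \cite{ACDF14}. Without a lower bound on the density, $W^{2,1}$ regularity fails \cite{Mo2}, and in a nonconvex domain $DP^*$ may jump across hypersurfaces. In cases (C) and (S) the physical density is moreover unknown and may vanish. To our knowledge, no global existence theorem for Eulerian solutions has been available in these two cases, or in nonconvex domains.

To state our main result, let
\[
\widehat\Omega=K\setminus\overline{K^\circ\setminus\Omega}.
\]
This relatively open subset of $K$ consists of $\Omega$ and of the boundary points near which $\Omega$ agrees with its convex hull.

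\begin{thm}[Global Eulerian solutions]\label{thm:main}
Assume \textup{(C)}, \textup{(S)} or \textup{(I)}. Let $P_0$ be a convex Lipschitz function such that $\rho[P_0]$ is nonzero and bounded.
\begin{enumerate}
\item[(i)] There is a dual solution starting from $P_0$.
\item[(ii)] For every such dual solution, with $\sigma_t=\sigma[P_t]$, there is a vector field $\bu$ such that $\sigma\bu\in L^\infty_{\rm loc}([0,\infty);L^1(\Omega))$ and
\begin{multline}\label{weak}
\int_0^\infty\!\!\int_\Omega\big(\partial_t\varphi+\bu\cdot D_x\varphi+b\cdot D_y\varphi\big)\Big|_{y=DP_t(x)}\,\sigma\dd x\dd t\\
+\int_\Omega\varphi(0,x,DP_0)\,\sigma_0\dd x=0
\end{multline}
for all $\varphi(t,x,y)\in C^1_c([0,\infty)\times\R^n\times\R^n)$ which vanish for $x$ in a neighborhood of $K\setminus\widehat\Omega$. The field $\bu$ is unique $\sigma$-almost everywhere.
\end{enumerate}
\end{thm}

Part (i) is essentially contained in \cite{BB,CuG,CM}; the new statement is (ii). The choices $\varphi=\zeta(t,x)$ and $\varphi=\zeta(t,x)y_i$ give \eqref{SG} in conservation form, throughout $\Omega$ and across the boundary of the vacuum region. General test functions show that the solution is renormalized.

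\begin{rem}
If $\Omega$ is convex, then $\widehat\Omega=\overline\Omega$, and \eqref{weak} includes the boundary condition $\sigma\bu\cdot\nu=0$. In general it includes this condition on $\widehat\Omega\cap\partial\Omega$. We do not assert it on the rest of the boundary, where the stability principle lets fluid leave at one point and return at another with the same value of $DP$. The mechanism is visible in the steady planar flow
\[
P=\tfrac14\big((|x_1|-1)_+^2+x_2^2\big),\qquad \bu=-J\big(x+\operatorname{sgn}(x_1)e_1\big)
\]
in the two lenses $\{|x_1|>1,\ (|x_1|+1)^2+x_2^2<9\}$, where $\sigma=a=1$.
\end{rem}

The proof uses local estimates in which no bound on the determinant appears. Here are two of them in their simplest form.

\begin{thm}[Local estimates]\label{thm:local}
Let $r\le1/8$, let $P$ be smooth on $\overline{B_{2r}}$ with $H=D^2P>0$, and set
\[
G(x)=\min_{z\in\partial B_r}\big(P(x)-P(z)-DP(z)\cdot(x-z)\big),\qquad x\in B_r.
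\]
Then
\begin{equation}\label{hardy0}
\int_{B_{r/2}}\frac{\mathrm dx}{G}\le\frac{C(n)}{r^2}\int_{B_r}\tr H^{-1}\dd x.
\end{equation}
Moreover, if $q$ is smooth and $\bv=H^{-1}Dq$, then for $0<h\le1$,
\begin{equation}\label{grad0}
\int_{\{G\ge h\}}|\bv|^2\dd x\le\frac Ch\int_{B_r}\big(H\bv\cdot\bv+(\dv\bv)^2\big)\dd x.
\end{equation}
\end{thm}

\begin{rem}
If $q=v\circ DP$, then $\bv=Dv\circ DP$, and $\dv\bv$ corresponds to $U^{ij}D_{ij}v/\det D^2P^*$. Thus \eqref{grad0} is a gradient estimate for the linearized Monge-Amp\`ere equation. It comes from a Bochner-Reilly identity; compare \cite{KM}. Letrouit and Manole \cite{LM} used identities of this kind globally, for log-concave measures, to prove sharp stability of Brenier potentials. Our contribution here is the localization by $G$. Inequality \eqref{hardy0} is a quantitative counterpart of Mooney's theorem \cite{Mo1} that, if $\det D^2P\ge1$, then $P$ is strictly convex outside a set of zero $\mathcal H^{n-1}$ measure.
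\end{rem}

Let us explain how these estimates lead to Theorem~\ref{thm:main}. The velocities of smooth approximations are bounded only in $L^1$. We do not rule out concentration. Instead, we show that the concentrated part is divergence free, so that it can be discarded. By freezing coefficients and applying the gradient estimate, we find that it is carried by segments on which $P$ is affine. By \eqref{hardy0}, the slopes of these segments form a set of zero capacity for the linearized operator. Hence the segments exchange no mass with the rest of the fluid.

Section~\ref{sec:pre} contains the construction of dual solutions and of their smooth approximations. The local estimates are proved in Section~\ref{sec:local}, with weights and up to a convex boundary. Section~\ref{sec:exist} completes the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:app} we return to the physical models, including flows with a free surface.

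\section{Preliminaries}\label{sec:pre}

In case (I) we normalize all potentials to vanish at a fixed point of $\Omega$. For a positive definite matrix $H$ we shall often use
\begin{equation}\label{CS}
|\bv|^2\le(\tr H^{-1})\,H\bv\cdot\bv,\qquad |H\bv|^2\le(\tr H)\,H\bv\cdot\bv.
\end{equation}

\subsection{Dual solutions}
The arguments in this subsection are those of \cite{BB,CuG,CM}. We include them because our domains are more general.

\begin{lem}\label{lem:static}
Let $\rho\ge0$ be nonzero, bounded and supported in $\overline{B_L}$. In case \textup{(I)} assume $\int\rho=\int_\Omega w$. Then $\rho=\rho[P]$ for some $L$-Lipschitz convex function $P$. Both $\sigma[P]$ and the restriction of $P$ to $\{\sigma[P]>0\}$ are determined by $\rho$.
\end{lem}

\begin{proof}
Case (I) is Brenier's theorem \cite{Br}. Otherwise let $g(s)=s_+^m$, let $g_1$ be a primitive of $g$, and minimize
\begin{equation}\label{functional}
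\int_\Omega w\,g_1(P-\Phi)\dd x+\int P^*\rho\dd y
\end{equation}
over $P\in C(K)$. Replacing $P$ by $\max_{|y|\le L}(x\cdot y-P^*(y))$ does not increase \eqref{functional}, so we may restrict to $L$-Lipschitz convex functions. On these the functional is coercive, since $g(-\infty)=0$ and $g(+\infty)=\infty$. Hence there is a minimizer. At points where $P^*$ is differentiable, the derivative of $(P+\varepsilon\zeta)^*$ at $\varepsilon=0$ is $-\zeta(DP^*)$. The Euler-Lagrange equation is therefore $(DP^*)_\#\rho=\sigma[P]$, which gives $\rho=\rho[P]$.

Suppose also $\rho=\rho[\tilde P]$. Integrate $\tilde P+\tilde P^*(DP)\ge P+P^*(DP)$ against $\sigma[P]$, exchange $P$ and $\tilde P$, and add. This gives $\int(\tilde P-P)(\sigma[P]-\sigma[\tilde P])\ge0$. The integrand is negative wherever the densities differ, so they coincide.
\end{proof}

Suppose that $P_k$ are uniformly Lipschitz and $\rho[P_k]\rightharpoonup\rho[P]$, with $P$ as in the lemma. Then $P_k$ is locally bounded, and each of its limit points has dual density $\rho[P]$. By uniqueness,
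\begin{equation}\label{stability}
\sigma[P_k]\to\sigma[P]\ \text{ in }L^1,\qquad DP_k\to DP\ \text{ a.e. in }\{\sigma[P]>0\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Fix a time step $\tau$. At time $j\tau$, apply Lemma~\ref{lem:static} to the current density, and let $\psi^\tau$ be the mollification of $P^*$ at scale $\tau$. On $[j\tau,(j+1)\tau]$, transport the density by $b(D\psi^\tau(y),y)$. This field is smooth, divergence free and of linear growth. The resulting densities $\rho^\tau_t$ are bounded by $\|\rho_0\|_{L^\infty}$. On bounded time intervals they have uniformly bounded supports and are weakly equicontinuous.

Along a sequence $\tau\to0$, we thus have $\rho^\tau_t\rightharpoonup\rho_t=\rho[P_t]$ for every $t$. For fixed $t$, the gradients $D\psi^\tau$ are compact in $L^1_{\rm loc}$. By Lemma~\ref{lem:static}, each limit point equals $DP_t^*$ $\rho_t$-a.e. Hence we can pass to the limit in the continuity equation.
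\end{proof}

\subsection{Smooth approximation}
Fix a dual solution and $T>0$. Choose $L$ so that $K\subset B_{L/3}$ and $P_t$ is $(L-2)$-Lipschitz for $t\le T$. Let $D_k\subset K$ be smooth uniformly convex domains converging to $K$ in the Hausdorff distance. Let $w_k$ be smooth, positive and uniformly bounded, with $w_k\to1_\Omega w$ a.e. in $K$ and $w_k\to w$ uniformly on compact subsets of $\widehat\Omega$. Put $\Phi_k=\Phi+|x|^2/(2k)$.

Let $\vartheta_k$ be a standard even mollifier supported in $B_{1/k}$. On $\overline{B_L}$ define
\[
\rho^k=c_k\big(\rho*\vartheta_k+k^{-1}\big),\qquad
b^k=\frac{\big(\rho\,b(DP_t^*,\cdot)\big)*\vartheta_k}{\rho*\vartheta_k+k^{-1}}.
\]
Here $c_k=1$, except in case (I), where $c_k\to1$ is fixed by $\int_{B_L}\rho^k=\int_{D_k}w_k$. The fields $b^k$ are uniformly bounded and vanish outside $B_{L-1}$, and $\partial_t\rho^k+\dv(\rho^kb^k)=0$. By \eqref{stability}, $b^k$ is continuous in time, so $\rho^k\in C^1([0,T];C^\infty(\overline{B_L}))$.

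We use the following theorem of Caffarelli \cite{Ca}; see also \cite{Ur}. The Brenier potential between two positive H\"older continuous densities on the closures of smooth, bounded, uniformly convex domains is $C^{2,\alpha}$ up to the boundary for some $\alpha>0$, and its gradient is a diffeomorphism of the closures.

\begin{lem}\label{lem:smooth}
There is $P^k\in C^1([0,T];C^\infty(\overline{D_k}))$, with $H_k=D^2P^k>0$, such that $DP^k_t:\overline{D_k}\to\overline{B_L}$ is a diffeomorphism pushing $\sigma^k=w_k(p^k)^m$ forward to $\rho^k_t$. Here $p^k=1$ in case \textup{(I)}, and $p^k=P^k-\Phi_k>0$ otherwise.
\end{lem}

\begin{proof}
Suppose first $m\ge1$. Let $g$ be any smooth function with $g'>0$, $g(-\infty)=0$ and $g(+\infty)=\infty$. Minimizing \eqref{functional} on $D_k$, we find a convex $P$ whose gradient pushes $\sigma=w_kg(P-\Phi_k)$ to $\rho^k_t$. By Caffarelli's theorem, $P\in C^{2,\alpha}(\overline{D_k})$ and
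\begin{equation}\label{BVP}
\rho^k_t(DP)\det D^2P=\sigma\ \text{ in }D_k,\qquad |DP|^2=L^2\ \text{ on }\partial D_k.
\end{equation}
With $H=D^2P$, the vector $HDP=\frac12D|DP|^2$ is a positive multiple of the outer normal $\nu$. Hence $DP\cdot\nu>0$, the boundary condition is oblique, and $P$ is smooth by Schauder theory. The linearization of the logarithm of the equation is
\[
q\mapsto\sigma^{-1}\dv(\sigma H^{-1}Dq)-(g'/g)\,q,
\]
and that of the boundary condition is a positive multiple of $H^{-1}Dq\cdot\nu$. This linear problem is invertible. The implicit function theorem and uniqueness give the dependence on $t$. In case (I) the same argument applies with $g=1$, modulo constants: one allows an unknown constant factor in \eqref{BVP}, and conservation of mass forces it to be $1$.

For $m\ge1$, consider a minimum point of $P-\Phi_k$. If it lay on $\partial D_k$, then $DP=D\Phi_k-c\nu$ there with $c\ge0$, and $L^2\le DP\cdot D\Phi_k<L^2$. So it is interior, $D^2P\ge I/k$ there, and \eqref{BVP} gives $w_kg(P-\Phi_k)\ge k^{-n-1}$ at that point. Choose $\varepsilon>0$ with $\varepsilon^m\max w_k<k^{-n-1}$, and choose $g(s)=s^m$ for $s\ge\varepsilon$. Then $P-\Phi_k>\varepsilon$ everywhere, which completes the proof.
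\end{proof}

We extend $P^k_t$ to an $L$-Lipschitz convex function on $\R^n$. These functions are uniformly bounded on $K$, by the normalization or by the bound on the mass. For each $t$, every limit point has dual density $\rho_t$. As in \eqref{stability},
\begin{equation}\label{conv}
\sigma^k_t\to\sigma_t\ \text{ in }L^1,\qquad DP^k_t\to DP_t\ \text{ a.e. in }\{\sigma_t>0\}.
\end{equation}

\subsection{Energy estimates}
Set $\pi^k=\partial_tP^k$, and define $\bu^k$ and $e^k$ by
\begin{equation}\label{approx}
H_k\bu^k+D\pi^k=b^k(DP^k)=b(x,DP^k)+e^k.
\end{equation}
Differentiate $\int\zeta(DP^k)\sigma^k=\int\zeta\rho^k$ in time, for arbitrary $\zeta\in C^\infty(\overline{B_L})$. We get $\int\zeta(DP^k)\partial_t\sigma^k=\int\sigma^k\bu^k\cdot D(\zeta\circ DP^k)$, that is,
\begin{equation}\label{mass}
\partial_t\sigma^k+\dv(\sigma^k\bu^k)=0\ \text{ in }D_k,\qquad\bu^k\cdot\nu=0\ \text{ on }\partial D_k.
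\end{equation}
The first estimate below is the energy estimate of \cite{Lo,ACDF14}, adapted to variable density. The second uses the skew-symmetry of $J$.

\begin{lem}\label{lem:energy}
There is $C$, independent of $k$ and $t\le T$, such that
\begin{equation}\label{energy}
\int_{D_k}\sigma^k\big(\tr H_k^{-1}+\Delta P^k+H_k\bu^k\cdot\bu^k+|\bu^k|\big)\dd x+\int_{D_k}\pi^k\partial_t\sigma^k\dd x\le C,
\end{equation}
where $\pi^k\partial_t\sigma^k\ge0$. Moreover, for each $t$,
\begin{equation}\label{error}
\int_{D_k}\sigma^kH_k^{-1}e^k\cdot e^k\dd x\to0.
\end{equation}
\end{lem}

\begin{proof}
Let $\psi_k$ be the Legendre transform of $P^k_t|_{\overline{D_k}}$. By the divergence theorem, $\int_{D_k}\Delta P^k$ and $\int_{B_L}\Delta\psi_k$ are bounded. Hence $\int\sigma^k\tr H_k^{-1}=\int\rho^k\Delta\psi_k\le C$. Multiplying \eqref{approx} by $\sigma^k\bu^k$ and using \eqref{mass} and \eqref{CS}, we obtain
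\[
\int\big(\sigma^kH_k\bu^k\cdot\bu^k+\pi^k\partial_t\sigma^k\big)\le C\int\sigma^k|\bu^k|\le C\Big(\int\sigma^kH_k\bu^k\cdot\bu^k\Big)^{1/2}.
\]
Since $\sigma^k$ is a nondecreasing function of $P^k$, we have $\pi^k\partial_t\sigma^k\ge0$, and \eqref{energy} follows.

For $|z|\le1/k$, put $d_z=\psi_k-P_t^*(\cdot+z)$. The matrix $M=J^TD^2\psi_kJ$ is nonnegative, and it is divergence free because $J$ is skew. We have
\[
b(DP_t^*(y+z),y+z)-b(D\psi_k(y),y)=a(y)JDd_z(y)+O(1/k).
\]
By the definition of $b^k$ and Jensen's inequality, the integral in \eqref{error} is at most
\begin{equation}\label{jensen}
C\int\vartheta_k(z)\int_{B_L}\rho_t(y+z)\,MDd_z\cdot Dd_z\dd y\dd z+\frac Ck\int_{B_L}\Delta\psi_k\dd y.
\end{equation}
By Lemma~\ref{lem:static}, every limit point of $\psi_k$ agrees with $P_t^*$ on $\supp\rho_t$. Hence there are $\delta_k\to0$ such that $|d_z(y)|<\delta_k$ whenever $y+z\in\supp\rho_t$.

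Fix $\zeta\in C_c^\infty(B_L)$ with $\zeta\ge0$ and $\zeta=1$ on $B_{L-1}$. For any convex Lipschitz function $\psi$, the measure $\zeta M^{ij}D_{ij}\psi$ is nonnegative and has mass $-\int MD\zeta\cdot D\psi\le C\|D\psi\|_{L^\infty}$. Thus $\dv(\zeta MDd_z)$ has uniformly bounded total variation. Testing it with the truncation of $d_z$ at $\pm\delta_k$ gives
\[
\int_{\{|d_z|<\delta_k\}}\zeta\,MDd_z\cdot Dd_z\dd y\le C\delta_k.
\]
Therefore \eqref{jensen} tends to zero.
\end{proof}

\section{Local estimates}\label{sec:local}

Throughout this section, $D$ is a smooth bounded convex domain, $P\in C^\infty(\overline D)$ and $H=D^2P>0$. We write $\ell_z$ for the affine function tangent to $P$ at $z$. We assume that $p\in C^\infty(\overline D)$ satisfies
\begin{equation}\label{p}
p>0,\qquad D^2(P-p)\ge\kappa I\ge0,
\end{equation}
and that either $m\ge1$, or $m=0$ and $p\equiv1$. All integrals are taken over subsets of $D$.

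Given a ball $B_r=B_r(x_0)$ which does not contain $\overline D$, set
\begin{equation}\label{G}
\Psi=\max_{z\in\overline D\setminus B_r}\ell_z,\qquad G=P-\Psi.
\end{equation}
Then $\Psi$ is convex, $G\ge0$, and $G=0$ on $\overline D\setminus B_r$. For $x\in D\cap B_r$, every maximizer $z$ lies on $\partial B_r$, because $\ell_z(x)$ decreases strictly as $z$ moves away from $x$ along a ray.

\subsection{Integrability of $1/G$}
The change of variables in the next proof is modelled on displacement interpolation \cite{Mc}.

\begin{lem}\label{lem:hardy}
There is $C=C(n,m)$ such that
\[
\int_{B_{r/2}}\frac{p^m}G\dd x\le\frac C{r^2}\int_{B_r}p^m\tr H^{-1}\dd x+2m\int_{B_r}p^{m-1}\dd x.
\]
\end{lem}

\begin{proof}
If $\Psi$ is differentiable at $x\in D\cap B_r$, the maximizer in \eqref{G} is $z(x)=(DP)^{-1}(D\Psi(x))$. For $0<s<1$, set
\[
T_s(x)=sx+(1-s)z(x)\in D\cap B_r.
\]
This map is injective. Indeed, suppose $T_s(x)=T_s(x')$, and take the scalar product of the difference with $D\Psi(x)-D\Psi(x')=DP(z)-DP(z')$. The result is a sum of two nonnegative terms. Hence $z=z'$, and then $x=x'$. By Alexandrov's theorem, $T_s$ is approximately differentiable a.e., with
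\[
DT_s=sI+(1-s)H(z)^{-1}D^2\Psi.
\]
The last product has nonnegative eigenvalues, so $\det DT_s\ge s^n$. The area formula gives
\begin{equation}\label{area}
\int_{B_r}f\circ T_s\dd x\le s^{-n}\int_{B_r}f\dd x\qquad\text{for all }f\ge0.
\end{equation}

By Taylor's formula and \eqref{CS},
\[
G(x)=\int_0^1(1-s)H(T_sx)(x-z)\cdot(x-z)\dd s\ge\frac{|x-z|^2}2\int_{1/4}^{1/2}\frac{\mathrm ds}{\tr H^{-1}(T_sx)}.
\]
The Cauchy-Schwarz inequality now yields
\begin{equation}\label{pointwise}
\frac{|x-z|^2}{G(x)}\le32\int_{1/4}^{1/2}\tr H^{-1}(T_sx)\dd s.
\end{equation}
If $m=0$, we integrate \eqref{pointwise} and use \eqref{area}.

If $m\ge1$, the inequality $P\ge\ell_z$ and the convexity of $P-p$ give
\[
p(T_sx)\ge s\big(p(x)-G(x)\big)+(1-s)p(z).
\]
Where $G\le p/2$, we thus have $p(T_sx)\ge p(x)/8$ for $s\ge1/4$, and we argue as before. Where $G>p/2$, we have $p^m/G\le2p^{m-1}$.
\end{proof}

\subsection{Gradient estimate}

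\begin{lem}\label{lem:gradient}
Let $r\le1/8$ and $0<h\le1$, and on $B_{2r}$ set
\[
\omega=1-|x-x_0|^2,\qquad\alpha=hp\omega,\qquad\lambda=\frac\alpha{\alpha+G}.
\]
Let $\bv$ be smooth on $\overline D\cap B_{2r}$ and tangent to $\partial D$. Assume that $H\bv$ is a gradient and that $\dv(p^m\bv)=p^mf$. Then
\begin{multline}\label{gradient}
h\int_{B_r}p^m\Big(p\,(\bv\cdot D\lambda)^2+(1-\lambda)^2(p+\kappa)|\bv|^2\Big)\dd x\\
\le C(m)\int_{B_r}p^m\big(H\bv\cdot\bv+pf^2\big)\dd x.
\end{multline}
\end{lem}

\begin{proof}
Since $H\bv$ is a gradient and $D^3P$ is symmetric, the matrix $S=HD\bv$ is symmetric. Hence
\[
\tr\big((D\bv)^2\big)=|H^{-1/2}SH^{-1/2}|^2\ge0.
\]
Put $g=p^m$. Direct differentiation gives
\[
g^{-1}\dv\big(g\,[(\bv\cdot D)\bv-f\bv]\big)=\tr\big((D\bv)^2\big)-D^2\log g(\bv,\bv)-f^2.
\]
We multiply this by $g\eta$, where
\[
\eta=\frac{\alpha G}{\alpha+G}=(1-\lambda)\alpha,
\]
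and integrate by parts twice. The function $\eta$ vanishes outside $B_r$. On $\partial D$ we have $\bv\cdot\nu=0$, and $(\bv\cdot D)\bv\cdot\nu\le0$ by convexity. We obtain
\begin{equation}\label{bochner}
-\int g\big(\eta D^2\log g+D^2\eta\big)(\bv,\bv)\dd x\le\int g\big(\eta f^2+2f\,\bv\cdot D\eta\big)\dd x.
\end{equation}
Here $\eta$ is Lipschitz and $D\eta\in BV$. Since $\eta$ is increasing in $G$ and $P-G$ is convex, the singular part of $D^2\eta$ is nonpositive. Thus \eqref{bochner} holds with $D^2\eta$ understood almost everywhere.

Put $\beta=\bv\cdot Dp/p$, so that $\beta=0$ if $m=0$. As $\eta\le p$ and $D^2p\le H$,
\[
-\eta D^2\log g(\bv,\bv)\ge\eta\beta^2-mH\bv\cdot\bv.
\]
Next,
\[
-D^2\eta(\bv,\bv)=2(\alpha+G)(\bv\cdot D\lambda)^2-\lambda^2D^2G(\bv,\bv)-(1-\lambda)^2D^2\alpha(\bv,\bv),
\]
and $D^2G\le H$. On $B_r$ we have $1/2\le\omega\le1$ and $|D\omega|\le1/4$. By \eqref{p},
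\begin{align*}
-D^2\alpha(\bv,\bv)&=h\big(2p|\bv|^2-\omega D^2p(\bv,\bv)-2p\beta\,\bv\cdot D\omega\big)\\
&\ge h\big(p+\tfrac\kappa2\big)|\bv|^2-\tfrac1{16}hp\beta^2-H\bv\cdot\bv.
\end{align*}
Since $(1-\lambda)^2hp\le2\eta$, the integrand on the left of \eqref{bochner}, divided by $g$, is at least
\begin{equation}\label{left}
\tfrac78\eta\beta^2+2\alpha(\bv\cdot D\lambda)^2+(1-\lambda)^2h\big(p+\tfrac\kappa2\big)|\bv|^2-(m+2)H\bv\cdot\bv.
\end{equation}
On the other hand,
\[
\bv\cdot D\eta=-\alpha\,\bv\cdot D\lambda+\eta\beta+(1-\lambda)hp\,\bv\cdot D\omega.
\]
Young's inequality gives
\begin{equation}\label{right}
\eta f^2+2f\,\bv\cdot D\eta\le\tfrac12\eta\beta^2+\alpha(\bv\cdot D\lambda)^2+\tfrac12(1-\lambda)^2hp|\bv|^2+5pf^2.
\end{equation}
Combining \eqref{bochner}, \eqref{left} and \eqref{right}, we obtain \eqref{gradient}.
\end{proof}

Theorem~\ref{thm:local} is the case $m=0$, $D=B_{2r}$ of these two lemmas, since $1-\lambda\ge1/2$ on $\{G\ge h\}$.

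\subsection{Capacity estimate}
For $0<2s<\diam D$, define
\begin{equation}\label{F}
F(x)=\min\big\{(P-\ell_x)(z)+(P-\ell_x)(z'):z,z'\in\overline D,\ |z-z'|\ge2s\big\}.
\end{equation}
Thus $F(x)$ is small when the tangent plane at $x$ nearly touches the graph along a segment of length $2s$. We can write $F=\widehat F(DP)$ with $\widehat F=2\psi-\Xi$. Here $\psi$ is the Legendre transform of $P$, and
\[
\Xi(y)=\max_{z,z'}\big((z+z')\cdot y-P(z)-P(z')\big)
\]
is convex, the maximum being taken over the same pairs.

\begin{lem}\label{lem:capacity}
Let $\zeta\in C^1(\R^n)$ be nonnegative, $h>0$ and $\chi=(1-F/h)_+$. Then
\[
\int\zeta\,p^mH^{-1}D\chi\cdot D\chi\dd x\le C\int_{\{F<h\}\cap\supp\zeta}\Big(\frac{p^m}h+p^{m-1}\Big)\dd x,
\]
where $C$ depends only on $n$, $m$, $\diam D$ and $\|\zeta\|_{C^1}$.
\end{lem}

\begin{proof}
Almost everywhere,
\[
V:=H^{-1}DF=2x-D\Xi(DP)=(x-z)+(x-z'),
\]
where $(z,z')$ is optimal in \eqref{F}. If $\Xi$ is replaced by a mollification, the corresponding field has divergence at most $2n$, because $\tr(D^2\Xi\,H)\ge0$. It also has nonnegative normal component on $\partial D$, because $\frac12D\Xi$ takes values in $\overline D$. Passing to the limit, we get
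\begin{equation}\label{super}
-\int V\cdot D\eta\dd x\le2n\int\eta\dd x\qquad\text{for all Lipschitz }\eta\ge0.
\end{equation}
By the convexity of $P-p$,
\[
Dp(x)\cdot(x-z)\le p(x)-p(z)+(P-\ell_x)(z),
\]
and similarly for $z'$. Hence $V\cdot Dp\le2p+F$. Taking $\eta=\zeta p^m(h-F)_+$ in \eqref{super}, we find
\[
\int_{\{F<h\}}\zeta p^mH^{-1}DF\cdot DF\dd x\le Ch\int_{\{F<h\}\cap\supp\zeta}(p^m+hp^{m-1})\dd x.
\]
It remains to divide by $h^2$.
\end{proof}

\section{Existence of the velocity}\label{sec:exist}

\subsection{Concentration at a fixed time}
We consider sequences with the following properties, where $(m,\kappa)$ is as in (C), (S) or (I), and $O$ is a relatively open subset of $K$.
\begin{enumerate}
\item[(H1)] $P_k$ is convex and $L$-Lipschitz on $\R^n$, and $(D_k,P_k,p_k)$ satisfies the assumptions of Section~\ref{sec:local}. The $p_k$ are uniformly Lipschitz. We have $P_k\to P$ and $p_k\to p$ uniformly, where $p=P-\Phi$ if $m\ge1$.
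\item[(H2)] The functions $w_k$ are smooth and positive, and converge uniformly on compact subsets of $O$ to a continuous function $w>0$. We put $\sigma_k=w_kp_k^m$.
\item[(H3)] The smooth fields $\bu_k$ are tangent to $\partial D_k$ and satisfy
\[
H_k\bu_k+D\pi_k=b(x,DP_k)+e_k,\qquad\dv(\sigma_k\bu_k)=p_k^mf_k,
\]
with $\pi_k$ smooth. For every compact $Z\subset O$,
\begin{gather*}
\sup_k\int_Zp_k^m\big(\tr H_k^{-1}+H_k\bu_k\cdot\bu_k+p_kf_k^2\big)<\infty,\\
\int_Zp_k^mH_k^{-1}e_k\cdot e_k\to0.
\end{gather*}
\item[(H4)] $A_k\subset D_k$ are Borel sets such that, for some $\Upsilon\ge0$ with $\Upsilon(s)/s\to\infty$ as $s\to\infty$,
\[
\int_{A_k}\sigma_k\to0,\qquad\sup_k\int_{D_k\setminus A_k}\Upsilon(|\bu_k|)\,\sigma_k<\infty.
\]
\end{enumerate}
Integrals of quantities with index $k$ are always restricted to $D_k$.

\begin{prop}\label{prop:conc}
Assume \textup{(H1)--(H4)}. Let $\varphi\in C^1_c(\R^n\times\R^n)$, and suppose that the $x$-projection of its support meets $K$ only in $O$. Then
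\[
\int_{A_k}\sigma_k\bu_k\cdot D_x\varphi(x,DP_k)\dd x\to0.
\]
\end{prop}

We need three lemmas. For a quantity $X$ depending on $k$ and on $h>0$, we write
\[
X\approx0\qquad\text{if}\qquad\lim_{h\to0}\limsup_{k\to\infty}|X|=0.
\]
For small $s>0$, define the lower semicontinuous function
\[
\Gamma_s(x)=\min\Big\{P(x)+P(z)-2P\Big(\frac{x+z}2\Big):z\in K,\ |z-x|\ge s\Big\},\quad x\in K.
\]
For a smooth convex function, this second difference is at most $(P-\ell_z)(x)$ and at most $(P-\ell_x)(z)$. Hence the functions $G_k$ and $F_k$ associated with $P_k$ by \eqref{G} and \eqref{F} satisfy, uniformly as $k\to\infty$,
\begin{equation}\label{compare}
G_k\ge\Gamma_{r/2}-o(1)\ \text{ on }D_k\cap B_{r/2},\qquad F_k\ge\Gamma_s-o(1)\ \text{ on }D_k.
\end{equation}

\begin{lem}\label{lem:small}
For every compact $Z\subset O$ and every small $s>0$,
\begin{gather}
\int_{Z\cap\{\Gamma_s\le h\}}\Big(\frac{p_k^m}h+p_k^{m-1}+p_k^m\Delta P_k\Big)\dd x\approx0,\label{small1}\\
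\lim_{h\to0}\frac1h\int_{Z\cap\{\Gamma_s\le hp\}}p^{m-1}\dd x=0.\label{small2}
\end{gather}
\end{lem}

\begin{proof}
Take a ball $B_r$ centered in $Z$, with $r<s/4$ and $K\cap\overline{B_r}\subset O$. Let $x\in K^\circ\cap B_{r/2}$, and let $z$ be optimal for $\Gamma_s(x)$. The midpoint $\bar z$ of $x$ and $z$ belongs to $D_k\setminus B_r$ for large $k$. Using the tangent plane at $\bar z$, we get
\[
G_k(x)\le P_k(x)+P_k(z)-2P_k(\bar z)\to\Gamma_s(x).
\]
Lemma~\ref{lem:hardy} and Fatou's lemma show that $p^m/\Gamma_s$ is integrable on $Z\cap\{p>0\}$. In particular, $\Gamma_s>0$ a.e. on this set.

On $\{p=0\}$ we have $p^{m-1}=0$ in case (C). In case (S), $P\ge\Phi$ on $K$, so at a.e. point of $\{p=0\}$ the functions $P$ and $\Phi$ have the same tangent plane. Since $\Phi$ is strictly convex, $\Gamma_s>0$ at such a point. In all cases, therefore, $p^{m-1}=0$ a.e. on $Z\cap\{\Gamma_s=0\}$. Dominated convergence now gives \eqref{small2} and the assertion for the first two terms in \eqref{small1}.

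For the third term, let $N=Z\cap\{\Gamma_s\le h\}$ and $\zeta=(1-\dist(\cdot,N)/h)_+$. For small $h$, the set $K\cap\supp\zeta$ lies in a fixed compact subset of $O$, and $\Gamma_{s/2}\le(1+2L)h$ on it. By the divergence theorem and the trace inequality on $D_k$, whose constant is uniform in $k$,
\[
\int\zeta p_k^m\Delta P_k\le C\|\zeta p_k^m\|_{W^{1,1}(D_k)}\le C\int_{\supp\zeta}\Big(\frac{p_k^m}h+p_k^{m-1}\Big)\approx0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:cutoff}
Let $\varphi$ be as in Proposition~\ref{prop:conc}, and let $Z$ be the intersection of $K$ with the $x$-projection of its support. Let $\bv_k$ be smooth near $Z$ in $\overline{D_k}$ and tangent to $\partial D_k$, with $\dv(p_k^m\bv_k)=p_k^mf_k$ and $\int_Zp_k^mH_k\bv_k\cdot\bv_k\le C$. Let $\chi=\chi_{k,h}$ be Lipschitz functions with values in $[0,1]$, which for large $k$ vanish on $Z\cap\{\Gamma_s>Ch\}$. If $\int_Zp_k^m|\bv_k\cdot D\chi|\approx0$, then
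\[
\int\chi\,p_k^m\bv_k\cdot D_x\varphi(x,DP_k)\approx0,\qquad\int_{Z\setminus A_k}\chi\,\sigma_k|\bu_k|\approx0.
\]
\end{lem}

\begin{proof}
We have $D[\varphi(x,DP_k)]=D_x\varphi+H_kD_y\varphi$. After integration by parts, the first integral equals
\[
-\int p_k^m\big(\varphi\,\bv_k\cdot D\chi+\chi\varphi f_k+\chi\,D_y\varphi\cdot H_k\bv_k\big).
\]
By \eqref{CS}, the last two terms are bounded by $C\big(\int_Z\chi^2(p_k^{m-1}+p_k^m\Delta P_k)\big)^{1/2}$, and we apply \eqref{small1}. The second assertion follows from (H4), because $\int_Z\chi\sigma_k\approx0$.
\end{proof}

Consider the compact set
\[
\mathcal G=\{(x,y):|y|\le L,\ x\in\partial P^*(y)\}
\]
and its subsets
\[
\mathcal W_s=\{(x,y)\in\mathcal G:\diam\partial P^*(y)>2s\},\qquad\mathcal W=\bigcup_{s>0}\mathcal W_s.
\]
All limit points of the graphs of $DP_k$ over $\overline{D_k}$ lie in $\mathcal G$.

\begin{lem}\label{lem:test}
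Let $B$ be an open ball, and let $\fm$ be a finite vector measure on $\mathcal G\cap(B\times\R^n)$. Suppose that
\[
\Big|\int D_x\varphi\cdot\mathrm d\fm\Big|\le\varepsilon\max_{\mathcal G}|D_x\varphi|\qquad\text{for all }\varphi\in C^1_c(B\times\R^n).
\]
Then $|\fm|(\mathcal G\setminus\mathcal W)\le\varepsilon$.
\end{lem}

\begin{proof}
Let $E\subset(\mathcal G\setminus\mathcal W)\cap(B\times\R^n)$ be compact, with projections $E_x$ and $E_y$. The projection $E\to E_y$ is a homeomorphism, and $E$ is the whole part of $\mathcal G$ above $E_y$. Take $\zeta\in C_c^1(B)$ equal to $1$ near $E_x$. Let $\mathbf F$ be a $C^1$ field with $|\mathbf F|\le1$, supported sufficiently close to $E_y$. By compactness of $\mathcal G$, the function $\varphi=\zeta(x)\,x\cdot\mathbf F(y)$ satisfies $D_x\varphi=\mathbf F(y)$ on $\mathcal G$. Shrinking the support, we get $|\int_E\mathbf F(y)\cdot\mathrm d\fm|\le\varepsilon$ for every $C^1$ field with $|\mathbf F|\le1$. Hence $|\fm|(E)\le\varepsilon$.
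\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We may pass to subsequences. Put $\bj_k=\sigma_k\bu_k$. By (H3) and \eqref{CS}, $\bj_k$ is bounded in $L^1$ on compact subsets of $O$. So we may assume that
\[
(\mathrm{id},DP_k)_\#(1_{A_k}\bj_k\dd x)\rightharpoonup\fm\qquad\text{on }O\times\R^n,
\]
where $\fm$ is carried by $\mathcal G$. We must show that $\int D_x\varphi\cdot\mathrm d\fm=0$. We may also assume that the measures
\[
\mu_k=p_k^m\big(\tr H_k^{-1}+\Delta P_k+H_k\bu_k\cdot\bu_k\big)\dd x
\]
converge to a locally finite measure $\mu$ on $O$.

\medskip
\emph{Step 1. Freezing the coefficients.}
Fix a compact set $Z\subset O$, a point $x_0\in Z$ and a small $r>0$. All balls in Steps 1 and 2 are centered at $x_0$. Put $w_0=w(x_0)$, and write $b(x_0,y)=My+c$. Then
\[
b(x_0,DP_k)=D\big[(x-x_0)\cdot b(x_0,DP_k)\big]-H_kM^T(x-x_0).
\]
By (H3), it follows that $H_k(w_k\bu_k)-E_k$ is a gradient, where
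\begin{align*}
E_k={}&w_0\big(e_k+b(x,DP_k)-b(x_0,DP_k)-H_kM^T(x-x_0)\big)\\
&+(w_k-w_0)H_k\bu_k.
\end{align*}
Estimating each term by the corresponding part of $\mu_k$, we find
\[
\limsup_{k\to\infty}\int_{B_{2r}}p_k^mH_k^{-1}E_k\cdot E_k\le\varepsilon(r)^2\mu(\overline{B_{2r}}),
\]
where $\varepsilon(r)\to0$ as $r\to0$, uniformly for $x_0\in Z$.

On $D_k\cap B_{2r}$, solve the conormal problem
\[
\mathbf z_k=H_k^{-1}(E_k-Dq_k),\qquad\dv(p_k^m\mathbf z_k)=0,\qquad\mathbf z_k\cdot\nu=0.
\]
The solution is smooth on $\overline{D_k}\cap B_{2r}$, and $\int p_k^mH_k\mathbf z_k\cdot\mathbf z_k\le\int p_k^mH_k^{-1}E_k\cdot E_k$. By \eqref{CS},
\begin{equation}\label{zsmall}
\limsup_{k\to\infty}\int_{B_{2r}}p_k^m|\mathbf z_k|\le\varepsilon(r)\mu(\overline{B_{2r}}).
\end{equation}
The field $\bv_k=w_k\bu_k-\mathbf z_k$ satisfies the assumptions of Lemma~\ref{lem:gradient} with $f=f_k$, and the right-hand side of \eqref{gradient} is bounded in $k$.

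\medskip
\emph{Step 2. The measure $\fm$ is carried by $\mathcal W$.}
Let $\lambda$ be as in Lemma~\ref{lem:gradient}, and put $\chi=(2\lambda-1)_+$. Then $1-\chi\le2(1-\lambda)$, and $\chi$ vanishes outside $\{G_k\le hp_k\}$. By \eqref{gradient}, \eqref{compare} and \eqref{small2},
\[
\int_{B_{r/2}}p_k^m|\bv_k\cdot D\chi|\le C\Big(\frac1h\int_{B_{r/2}\cap\{G_k\le hp_k\}}p_k^{m-1}\Big)^{1/2}\approx0.
\]
So Lemma~\ref{lem:cutoff} applies, with $s=r/2$, to every $\varphi\in C^1_c(B_{r/2}\times\R^n)$. For fixed $h$, \eqref{gradient} also gives
\begin{equation}\label{good}
\int_{A_k\cap B_r}(1-\chi)p_k^m|\bv_k|\le C\Big(\frac1h\int_{A_k\cap B_r}\frac{p_k^m}{p_k+\kappa}\Big)^{1/2}\to0.
\end{equation}
Here we used $\int_{A_k\cap B_r}p_k^m\to0$, together with H\"older's inequality in case (C).

Since $\bj_k=p_k^m(\bv_k+\mathbf z_k)$, we can write
\begin{align*}
1_{A_k}\bj_k={}&\chi p_k^m\bv_k-(1-1_{A_k})\chi\bj_k+1_{A_k}(1-\chi)p_k^m\bv_k\\
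&+\big(\chi+1_{A_k}(1-\chi)\big)p_k^m\mathbf z_k.
\end{align*}
Integrate against $D_x\varphi(x,DP_k)$. We use Lemma~\ref{lem:cutoff} for the first two terms, \eqref{good} for the third, and \eqref{zsmall} for the last. Letting $k\to\infty$ and then $h\to0$, we obtain
\[
\Big|\int D_x\varphi\cdot\mathrm d\fm\Big|\le\varepsilon(r)\mu(\overline{B_{2r}})\max_{\mathcal G}|D_x\varphi|.
\]
By Lemma~\ref{lem:test}, $|\fm|\big((B_{r/2}\times\R^n)\setminus\mathcal W\big)\le\varepsilon(r)\mu(\overline{B_{2r}})$. Cover $Z$ by such balls $B_{r/2}$, with bounded overlap of the $\overline{B_{2r}}$, and let $r\to0$. We conclude that $|\fm|\big((Z\times\R^n)\setminus\mathcal W\big)=0$.

\medskip
\emph{Step 3. Conclusion.}
Now let $\varphi$ be as in the statement, and let $Z$ be as in Lemma~\ref{lem:cutoff}. Fix a small $s>0$, and put $\chi=(1-F_k/h)_+$. By Lemma~\ref{lem:capacity}, \eqref{compare} and \eqref{small1},
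\[
\int_Z|\bj_k\cdot D\chi|\le C\Big(\int_Zp_k^mH_k^{-1}D\chi\cdot D\chi\Big)^{1/2}\approx0.
\]
Lemma~\ref{lem:cutoff}, applied to $w_k\bu_k$, gives $\int_{A_k}\chi\,\bj_k\cdot D_x\varphi\approx0$.

We have $F_k=\widehat F_k(DP_k)$, where the $\widehat F_k$ are uniformly Lipschitz and locally uniformly bounded. Along a subsequence, they converge locally uniformly to some $\widehat F\ge0$. Therefore
\[
\lim_{h\to0}\int\big(1-\widehat F(y)/h\big)_+\,D_x\varphi\cdot\mathrm d\fm=0.
\]
If $\diam\partial P^*(y)>2s$, then $\widehat F(y)=0$. To see this, approximate two points of $\partial P^*(y)$ at distance greater than $2s$ by points of $D_k$. By Step 2, it follows that
\[
\Big|\int D_x\varphi\cdot\mathrm d\fm\Big|\le\int_{\mathcal W\setminus\mathcal W_s}|D_x\varphi|\dd|\fm|.
\]
The right-hand side tends to zero with $s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(ii)}
We begin with uniqueness. Let $\bu$ and $\bu'$ satisfy \eqref{weak} on a time interval. For a.e. $t$, the measure $\fm=(\mathrm{id},DP_t)_\#(\sigma_t(\bu-\bu'))$ annihilates $D_x\varphi$ for all $\varphi\in C^1_c(\Omega\times\R^n)$. It does not charge $\mathcal W$, because $\rho_t$ is absolutely continuous. By Lemma~\ref{lem:test}, $\fm=0$. In particular, it suffices to construct $\bu$ on $[0,T]$ for each $T$.

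We use the approximations of Section~\ref{sec:pre}. By \eqref{approx} and \eqref{mass},
\begin{equation}\label{weakk}
\frac{\mathrm d}{\mathrm dt}\int\sigma^k\varphi(t,x,DP^k)=\int\sigma^k\big(\partial_t\varphi+\bu^k\cdot D_x\varphi+(b+e^k)\cdot D_y\varphi\big).
\end{equation}
By \eqref{CS} and Lemma~\ref{lem:energy}, $\int\sigma^k|e^k|\to0$ for each $t$, and the $e^k$ are uniformly bounded. In view of \eqref{conv}, only the term containing $\bu^k$ needs attention.

We separate the concentrating part of $\bu^k$ by the usual truncation. Pass to a subsequence such that
\[
I(M)=\lim_{k\to\infty}\iint_{\{|\bu^k|\le M\}}\sigma^k|\bu^k|\dd x\dd t
\]
exists for every integer $M$. Choose $M_k\to\infty$ so slowly that the corresponding integrals over $\{|\bu^k|\le M_k\}$ converge to $\sup_MI(M)$. Put $A_k(t)=\{|\bu^k_t|>M_k\}$. Then $(1-1_{A_k})\bu^k$ is uniformly integrable with respect to $\sigma^k\dd x\dd t$. By de la Vall\'ee Poussin's criterion, there is a superlinear $\Upsilon\ge0$ such that
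\[
S_k(t)=\int_{D_k\setminus A_k(t)}\Upsilon(|\bu^k|)\,\sigma^k\dd x\qquad\text{satisfies}\qquad\int_0^TS_k\dd t\le C.
\]

The fields $(1-1_{A_k})\sigma^k\bu^k$, extended by zero, are equi-integrable on $[0,T]\times K$, and tend to zero in $L^1(\{\sigma=0\})$. Along a subsequence, they converge weakly in $L^1$ to a field of the form $\sigma\bu$. By \eqref{energy}, $\int\sigma|\bu|\dd x\le C$ for a.e. $t$. By \eqref{conv} and Egorov's theorem,
\[
\iint(1-1_{A_k})\,\sigma^k\bu^k\cdot D_x\varphi(t,x,DP^k)\to\iint\sigma\bu\cdot D_x\varphi(t,x,DP).
\]

It remains to consider the uniformly bounded functions
\[
R_k(t)=\int_{A_k(t)}\sigma^k\bu^k\cdot D_x\varphi(t,x,DP^k)\dd x.
\]
Fix $t$ and $N>0$. Any subsequence along which $S_k(t)\le N$ has a further subsequence satisfying (H1)--(H4) with $O=\widehat\Omega$. Indeed, $f_k=-mw_k\pi^k/p^k$, so that
\[
(p^k)^{m+1}f_k^2=mw_k\pi^k\partial_t\sigma^k,
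\]
and (H3) follows from Lemma~\ref{lem:energy}. Also, $\int_{A_k(t)}\sigma^k\le C/M_k$. Proposition~\ref{prop:conc} therefore shows that $R_k1_{\{S_k\le N\}}\to0$ for every $t$. Since $|\{S_k>N\}|\le C/N$, we conclude that $R_k\to0$ in $L^1(0,T)$. Passing to the limit in \eqref{weakk}, we obtain \eqref{weak} for test functions supported in $\{t<T\}$. \qed

\section{Application to atmospheric and oceanic models}\label{sec:app}

In this section, $J(x_1,x_2,x_3)=(-x_2,x_1,0)$ if $n=3$, and $J(x_1,x_2)=(-x_2,x_1)$ if $n=2$.

\subsection{The compressible semigeostrophic equations}
Let $\mathcal O\subset\R^3$ be a bounded domain, with coordinates $X$ chosen so that the third axis is the axis of rotation. In suitable units, the model of \cite{Sh,CM} for a gas with adiabatic exponent $1<\gamma<2$ reads
\begin{equation}\label{CSG}
\left\{
\begin{aligned}
&\partial_t(\varrho\bu^g)+\dv(\varrho\bu^g\otimes\mathbf U)+\varrho J\mathbf U+\varrho D\phi+D\mathsf p=0,\\
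&\partial_t\varrho+\dv(\varrho\mathbf U)=0,\qquad\partial_t(\varrho\theta)+\dv(\varrho\theta\mathbf U)=0,\\
&\varrho J\bu^g+\varrho D\phi+D\mathsf p=0,\qquad\mathsf p=\tfrac{\gamma-1}\gamma(\varrho\theta)^\gamma.
\end{aligned}\right.
\end{equation}
Here $\varrho$ is the density, $\theta$ the potential temperature, $\mathsf p$ the pressure, $\mathbf U$ the velocity and $\bu^g$ the geostrophic wind. As for the geopotential $\phi$, we assume that it is $C^1$ near $\overline{\mathcal O}$, that $D_3\phi>0$ there, and that
\[
\mathcal T(X)=\big(X_1,\ X_2,\ \phi(X)+\tfrac12(X_1^2+X_2^2)\big)
\]
is injective on $\overline{\mathcal O}$. This holds for $\phi=X_3$. It also holds for a spherical planet, $\phi=-1/|X|$, if $\overline{\mathcal O}\subset\{X_3>0\}$.

The map $\mathcal T$ turns the transport cost of \cite{CM} into a bilinear one. Let $\Omega=\mathcal T(\mathcal O)$ and $m=1/(\gamma-1)$. We say that a state is \emph{stable} if there is a convex function $P$ such that, with $x=\mathcal T(X)$ and $y=DP(x)$,
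\begin{equation}\label{stable}
\varrho\theta=P(x)_+^m,\qquad\theta=-1/y_3,\qquad\bu^g=J(\theta y-X),
\end{equation}
the last two relations being imposed where $P>0$. There we have
\[
D\mathsf p=\varrho\theta\,D(P\circ\mathcal T)=\varrho\big((\theta y_1-X_1,\theta y_2-X_2,0)-D\phi\big),
\]
so stable states satisfy the last line of \eqref{CSG}. Note that $\Omega$ is not convex even when $\mathcal O$ is a box and $\phi=X_3$.

\begin{thm}\label{thm:compressible}
Let the initial state be given by \eqref{stable} with $P_0$ convex and Lipschitz. Suppose that $\Omega\cap\{P_0>0\}$ is nonempty and that, for some $c>0$,
\[
D_3P_0\le-c,\qquad\det D^2P_0\ge cP_0^m\qquad\text{a.e. in this set}.
\]
Then \eqref{CSG} has a distributional solution in $[0,\infty)\times\mathcal O$ with this initial state. It is stable at all times, and $\varrho\mathbf U\in L^\infty_{\rm loc}([0,\infty);L^1(\mathcal O))$. It satisfies $\varrho\mathbf U\cdot\nu=0$ weakly on the part of $\partial\mathcal O$ that $\mathcal T$ maps into $\widehat\Omega$.
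\end{thm}

For $\phi=X_3$ and a vertical cylinder with convex base, this part of the boundary consists of the ground and the side walls.

\begin{proof}
Let $w$ be a positive continuous extension of $(1/D_3\phi)\circ\mathcal T^{-1}$, and let $a(y)=-y_3$. Then $\sigma\dd x=\mathcal T_\#(\varrho\theta\dd X)$. By the area formula, the assumption on $\det D^2P_0$ implies that $\rho[P_0]$ is bounded. Apply Theorem~\ref{thm:main} in case (C). Define the state by \eqref{stable}, and put $\mathbf U=(D\mathcal T)^{-1}\,\bu\circ\mathcal T$.

Since $b_3=0$, the $y_3$-marginal of $\rho_t$ is constant in time. So $\theta$ stays between two positive constants. For $\zeta=\zeta(t,x)$, the choices $\varphi=\zeta$ and $\varphi=-y_3\zeta$ in \eqref{weak} give the second line of \eqref{CSG} and the boundary condition. Finally, $\bu^g/\theta=b=J(y+y_3x)$, and
\[
(\bu\cdot D_x+b\cdot D_y)\,b=J(b+y_3\bu)=\theta^{-1}J(\bu^g-\mathbf U).
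\]
The choice $\varphi=\zeta b_i$ therefore gives
\[
\partial_t(\varrho\bu^g)+\dv(\varrho\bu^g\otimes\mathbf U)=\varrho J(\bu^g-\mathbf U).
\]
Together with the last line of \eqref{CSG}, this is the first line.
\end{proof}

\subsection{The shallow water equations}
In case (S) with $n=2$ and $w=a=1$, the function $\sigma$ is the depth of the fluid, and $\bu^g=b(x,DP)=JD\sigma$ where $\sigma>0$. The same computation turns \eqref{weak} into
\[
\partial_t\sigma+\dv(\sigma\bu)=0,\qquad\partial_t(\sigma\bu^g)+\dv(\sigma\bu^g\otimes\bu)+\sigma J\bu+\sigma D\sigma=0.
\]
Thus the solutions of Cullen and Gangbo \cite{CuG} with bounded dual density solve the shallow water system in physical variables. Dry regions are allowed, and in a convex basin the solutions satisfy the no-flux condition on the whole boundary.

\subsection{Free surfaces and bottom topography}
Two further models have $a=1$ and $\sigma[P]=1_\Omega\,g(P-\Phi)$ with other choices of $g$ and $\Phi$.
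\begin{enumerate}
\item[(F)] Incompressible flow with a free upper surface \cite{CGKP,Ch}. Here $n=3$, $g=1_{(0,\infty)}$ and $\Phi=(x_1^2+x_2^2)/2$. The mass of the fluid is less than $|\Omega|$.
\item[(T)] Shallow water over a bottom of height $B\in C(\R^2)$. Here $n=2$, $g(s)=s_+$ and $\Phi=|x|^2/2+B$.
\end{enumerate}
For these models we obtain the equations in the fluid region. We make no claim about a kinematic condition on its free boundary.

\begin{thm}\label{thm:free}
In cases \textup{(F)} and \textup{(T)}, Theorem~\ref{thm:main} holds for test functions whose support, intersected with $\{x\in K\}$, lies in $\{x\in\widehat\Omega,\ P_t(x)>\Phi(x)\}$.
\end{thm}

\begin{proof}
Choose smooth $\Phi_k\to\Phi$, uniformly on $K$. Choose smooth, locally uniformly bounded $g_k$ with $g_k'>0$, $g_k(-\infty)=0$, $g_k(+\infty)=\infty$, and $g_k\to g$ in $C^1_{\rm loc}(\R\setminus\{0\})$.

We first check Lemma~\ref{lem:static} and the convergence statements \eqref{stability} and \eqref{conv}. In case (T) the proofs are unchanged. In case (F), the same monotonicity argument shows that $\rho$ determines $\sigma$, and hence $DP$ on the fluid region. So it determines $(P-\Phi)_+$ on $\Omega$, because $\Omega$ is connected and contains a dry set of positive measure. The condition on the mass keeps the potentials bounded in all the limits considered. If they converge to $P$, any weak limit $\sigma$ of the densities satisfies $(DP)_\#\sigma=\rho$, and equals $\sigma[P]$ off $\{P=\Phi\}$. Almost everywhere on $\{P=\Phi\}$, $DP$ lies in the plane $\{y_3=0\}$, which is $\rho$-null. Thus $\sigma=0$ there, and the densities converge to $\sigma[P]$ in $L^1$. Applied to the minimizers of \eqref{functional} for $g_k$, this also gives existence in Lemma~\ref{lem:static}. Part (i) follows as before.

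The first paragraph of the proof of Lemma~\ref{lem:smooth} provides smooth approximations with $\sigma^k=w_kg_k(P^k-\Phi_k)$. Lemma~\ref{lem:energy} holds for them, with $\pi^k\partial_t\sigma^k=w_kg_k'(\pi^k)^2$. Fix $t$ and let $O=\widehat\Omega\cap\{P_t>\Phi\}$. On compact subsets of $O$, the functions $\sigma^k$ converge uniformly to a positive continuous function, and $\partial_t\sigma^k$ is bounded in $L^2$. Hence Proposition~\ref{prop:conc} applies with $m=0$, $p_k=1$, the weights $\sigma^k$ in place of $w_k$, and $f_k=-\partial_t\sigma^k$. The proof of Theorem~\ref{thm:main}(ii) now gives the result.
\end{proof}

\end{document}
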